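# Finiteness of Hodge numbers for generalized Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that reflexive Gorenstein cones of fixed Calabi–Yau dimension and arbitrary rank have only finitely many stringy $E$-polynomials, up to scalar multiples. This answers a question of Batyrev and Nill. The theorem does not require reflexivity. It also applies to stable abelian gauged linear sigma models of fixed central charge, whether or not they have a geometric or Landau–Ginzburg phase.

## 1. Introduction

### The problem and earlier results

Batyrev and Borisov [BB1] attach a family of generalized Calabi–Yau manifolds to a reflexive Gorenstein cone of rank $D$ and index $r$. They conjecture that it defines an $N=2$ superconformal theory, and that duality of cones is mirror symmetry. The expected central charge is $3d$, where $d=D-2r$ is the *Calabi–Yau dimension*. The construction includes the complete intersections given by nef-partitions, as well as non-geometric theories such as mirrors of rigid Calabi–Yau manifolds.

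Extending a formula of [BB2, BM], Batyrev and Nill [BN] defined a stringy $E$-function for every such cone. Nill and Schepers [NS] proved that it is a polynomial
$$E_{\rm st}=\sum(-1)^{p+q}h^{p,q}u^pv^q,\qquad h^{p,q}\ge0 .$$
Knupfer and Nill [KN] recently proved that it is zero or has degree $2d$. By Poincaré duality, $h^{0,0}\neq0$ in the second case.

For fixed $d$ the rank is unbounded and there are infinitely many cones. The analogue of Yau's finiteness problem asks whether their Hodge numbers are bounded. A free join with the segment $[0,2]$ doubles $E_{\rm st}$ and preserves $d$. So Batyrev and Nill asked whether there are finitely many $E_{\rm st}$ for each $d$ *up to scalar multiples* [BN, Question 4.21]. The following was known.

* In each fixed rank there are finitely many cones [LZ]. This settles the case $r=1$.
* There are finitely many Landau–Ginzburg weight systems of given central charge without mass terms [KrS].
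* The answer is positive for smooth Gorenstein polytopes [LN].
* Borisov and Li [BL1] proved birational boundedness for the complete intersections given by nef-partitions, and hence boundedness of their Hodge numbers. They singled out general reflexive Gorenstein cones as an open problem.

### Results

Let $M,N$ be dual lattices of rank $D\ge1$. A **Calabi–Yau datum** consists of a finite set $A\subset M$ and elements $\mathbf m\in M$, $\mathbf n\in N$, such that $\langle a,\mathbf n\rangle=1$ for all $a\in A$ and
$$\mathbf m\in\operatorname{int}\sigma,\qquad \mathbf n\in\operatorname{int}\operatorname{cone}(B).$$
Here
$$\sigma=\operatorname{cone}(A),\qquad B=\{b\in\sigma^\vee\cap N:\langle\mathbf m,b\rangle=1\}.$$
Put $r=\langle\mathbf m,\mathbf n\rangle$. The *dimension* of the datum is $d=D-2r$. Reflexive Gorenstein cones are the case $\operatorname{cone}(B)=\sigma^\vee$.

On $\mathbb T=\operatorname{Spec}\mathbb C[M]$ consider $W=\sum_{a\in A}c_ax^a$, with the $c_a$ algebraically independent over $\mathbb Q$. For $\nu\in\sigma^\vee\cap N$, let $W_\nu$ be the sum of the terms with $\langle a,\nu\rangle=0$. Write $E$ for the Hodge–Deligne polynomial and $L=uv$. Define
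$$e(\nu)=E(\{W_\nu=0\})-E(\{W_\nu=1\}),\qquad 
\mathcal E=L^{-r}\sum_{\nu\in\sigma^\vee\cap N}L^{-\langle\mathbf m,\nu\rangle}e(\nu), \tag{1}$$
where the level sets are taken in $\mathbb T$. The series converges for $|L|>1$ to a rational function of $u,v$.

**Theorem 1.** *For every $d$ there is a finite set $\mathcal F_d\subset\mathbb Q(u,v)$ such that, for every Calabi–Yau datum of dimension $d$, the function $\mathcal E$ is a positive integer multiple of an element of $\mathcal F_d$.*

**Corollary 2.** *Up to scalar multiples, reflexive Gorenstein cones of Calabi–Yau dimension $d$ have finitely many stringy $E$-polynomials. Their Hodge numbers satisfy $h^{p,q}\le C(d)\,h^{0,0}$. In particular, only finitely many Hodge diamonds with $h^{0,0}=1$ occur.*

By a phase of an *abelian Calabi–Yau gauged linear sigma model* we mean the following data:

* a toric orbifold $\mathcal X$, whose simplicial fan $\Sigma$ has convex support and ray generators $b\in N$ with $\langle\mathbf m,b\rangle=1$;
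* an R-symmetry $\mathbf n\in N\cap\operatorname{int}|\Sigma|$;
* a regular function $W=\sum_Ac_ax^a$ on $\mathcal X$ with $\langle a,\mathbf n\rangle=1$, generic coefficients and compact critical locus.

Call the model *stable* if $\mathbf m\in\operatorname{int}\operatorname{cone}(A)$. This is the mirror of the condition on $\mathbf n$. For a Berglund–Hübsch model it says that the transposed polynomial has positive weights. The Hodge polynomial of the model is the sum over sectors
$$E_{\rm orb}(\mathcal X,W)=L^{-r}\sum_{\mathcal Y}L^{\operatorname{age}\mathcal Y}\bigl(E(\mathcal Y\cap W^{-1}(0))-E(\mathcal Y\cap W^{-1}(1))\bigr),$$
with $E$ computed on coarse spaces.

**Corollary 3.** *Up to scalar multiples, stable models of central charge $3d$ have finitely many Hodge polynomials, whatever the number of fields and the rank of the gauge group.*

The bounds are not effective, and we make no claim about deformation types.

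### Method

We write $\mathcal E$ as an oscillatory integral over a local field. All but boundedly many variables either occur quadratically in $W$ or are eliminated by Lagrange multipliers (§4). Half-integrality of fractional matchings shows that the remaining variables parametrize a $\frac12$-lc variety of Fano type, which is bounded by Birkar's theorem (§5). Using this bound, a descent on graphs makes the quadratic part constant up to rescaling (§6). We then integrate out the quadratic variables (§§7–8).

Lemma 6 is related to the Cayley decompositions of [HNP] and the half-integral decompositions of [BL2]. Lemma 7 adapts the key idea of [BL1].

## 2. Tools

We use three published results.

**(A) Boundedness** [Bi, Corollary 1.2]. Fix $\delta$ and $\epsilon>0$. Consider projective varieties $V$ of dimension $\delta$ with a big boundary $\Delta$ such that $(V,\Delta)$ is $\epsilon$-lc and $K_V+\Delta\sim_{\mathbb Q}0$. These varieties form a bounded family.

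**(B) Adjunction.** A rational $k$-canonical form $\theta$ has *log discrepancy* $1+\operatorname{ord}_P(\theta)/k$ along a prime divisor $P$. It *has no zeros* on a normal variety $X$ if $\operatorname{ord}_P\theta\le0$ for all $P\subset X$.

Suppose $\theta$ has no zeros on $X$. Suppose that, at the generic point of a subvariety $V_0$, the variety $X$ is smooth, $V_0$ is cut out transversally by $f_1,\dots,f_j$, and $(f_1\cdots f_j)^k\theta$ generates $kK_X$. Then the iterated residue of $\theta$ has no zeros on the normalization of $V_0$. For $j=1$ this is the effectivity of the different [Ko, §4.1]. The general case follows by induction.

**(C) Point counts** [Ka, Theorem 6.1.2]. Let $X_i$ be complex varieties spread out over a finitely generated ring $\mathcal A\subset\mathbb C$, and let $R_i\in\mathbb Q(q)$. If $\sum R_i(q)\,\#X_i(\mathbb F_q)=0$ for all homomorphisms $\mathcal A\to\mathbb F_q$, then $\sum R_i(L)E(X_i)=0$. This form of Katz's theorem follows by clearing denominators.

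### The oscillatory integral

For a given datum, only finitely many varieties, functions and identities occur below. We spread them out over a ring $\mathcal A$ containing $\frac12$ and $\sqrt{-1}$. We enlarge $\mathcal A$ so that all smoothness, normal crossing and non-vanishing statements persist under every map $\mathcal A\to\mathbb F_q$.

Let $\mathbb K=\mathbb F_q((\pi))$, with valuation ring $\mathcal O$ of measure $1$. Write $\operatorname{ac}$ for the leading coefficient and $\chi$ for the quadratic character of $\mathbb F_q^\times$. Since $-1$ is a square, there is an additive character $\psi_0$ of $\mathbb F_q$ with quadratic Gauss sum $+\sqrt q$. Let $\psi$ be $\psi_0$ applied to the constant coefficient. It is trivial on $\pi\mathcal O$ and nontrivial on $\mathcal O$.

For $\nu\in N$ put $\mathbb T_\nu=\{x\in\mathbb T(\mathbb K):\operatorname{val}x^m=\langle m,\nu\rangle\text{ for all }m\}$. We use the same subscript notation for subvarieties of other tori. Set
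$$I_\nu=\int_{\mathbb T_\nu}\psi(W)\,|x^{\mathbf m}\,d\log x| .$$

**Lemma 4.** *If $\nu\notin\sigma^\vee$ then $I_\nu=0$. Otherwise, counting points of $\mathbb T(\mathbb F_q)$,*
$$I_\nu=q^{-D-\langle\mathbf m,\nu\rangle}\bigl(\#\{W_\nu=0\}-\#\{W_\nu=1\}\bigr).$$
*Replacing $W$ by $\lambda W$ with $\lambda\in\mathcal O^\times$ does not change $I_\nu$.*

*Proof.* The cocharacter $\mathbf n$ rescales $W$, which gives the last claim. It also shows that the nonzero fibres of $W_\nu$ have equal size, which gives the formula.

Now let $\min_A\langle a,\nu\rangle=-k<0$, and let $W'$ be the sum of the terms attaining the minimum. By Bertini's theorem and homogeneity, $W'$ has no critical point on $\mathbb T$. The substitution $x\mapsto x(1+\pi^k\xi)$, with $\xi\in\mathcal O^D$, therefore changes $W$ modulo $\pi\mathcal O$ by a nonzero linear form in $\xi\bmod\pi$. Hence $I_\nu=0$. ∎

Thus $\sum I_\nu$ converges absolutely, and $q^{D-r}\sum I_\nu$ is the point-count version of (1).

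## 3. Deduction of the corollaries

*Proof of Corollary 2.* By Theorem 1 and [KN], it suffices to show $\mathcal E=E_{\rm st}$. Let $F,G$ range over the faces of $\sigma$, with dual faces $F^*,G^*$. Let $g$ be Stanley's $g$-polynomial. By definition [BN, NS],
$$E_{\rm st}=L^{-r}\sum_G(-u)^{\dim G}\,\tilde S(G,v/u)\,\tilde S(G^*,L).$$
Here $\tilde S$ is the local $h^*$-polynomial, so that
$$\tilde S(G^*,L)=\sum_{F\supset G}(-1)^{\dim F-\dim G}\,h^*_{F^*}(L)\,g([G,F],L).$$

Let $\nu\in\operatorname{relint}F^*$ and $j=\dim F\ge1$. Then $W_\nu$ defines a nondegenerate hypersurface $Z_F\subset(\mathbb C^*)^{j-1}$, and
$$e(\nu)=(L-1)^{D-j}\bigl(L\,E(Z_F)-(L-1)^{j-1}\bigr).$$
The formula of Batyrev–Borisov and Borisov–Mavlyutov ([BB2, BM]; see also [KaS, Theorem 1.5]) states that
$$L\,E(Z_F)-(L-1)^{j-1}=(-1)^j\sum_{G\subset F}u^{\dim G}\,\tilde S(G,v/u)\,g([G,F],L).$$
The resulting expression for $e(\nu)$ is also correct for $j=0$. Ehrhart reciprocity gives
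$$\sum_{\nu\in\operatorname{relint}F^*}L^{-\langle\mathbf m,\nu\rangle}=\frac{h^*_{F^*}(L)}{(L-1)^{D-j}}.$$
Substituting in (1) and summing over $F\supset G$ gives $E_{\rm st}$. ∎

*Proof of Corollary 3.* The ray generators of $\Sigma$ lie in $B$, so $(A,\mathbf m,\mathbf n)$ is a Calabi–Yau datum. We show $\mathcal E=E_{\rm orb}$.

Let $\tau\in\Sigma$ have generators $b_j$ and torus orbit $O_\tau$. Each lattice point of $\operatorname{relint}\tau$ is uniquely $\sum(k_j-\theta_j)b_j$, with integers $k_j\ge1$ and a box element $\sum\theta_jb_j\in N$, $0\le\theta_j<1$. Summing over the $k_j$ gives the factor $L^{\sum\theta_j}(L-1)^{-\dim\tau}$. Hence the part of (1) with $\nu\in|\Sigma|$ equals $E_{\rm orb}$.

The other lattice points are partitioned into the sets
$$N_{\lambda,\tau}=\{\nu\in N:\nu+\lambda\mathbf n\in\operatorname{relint}\tau\},\qquad\lambda>0,\quad\tau\subset\partial|\Sigma| .$$
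By (C), it suffices to show that the $I_\nu$ sum to zero on each of them. If some $a\in A$ vanishes on $\tau$, then $\langle a,\nu\rangle=-\lambda$ and Lemma 4 applies. So assume that $W$ vanishes on $O_\tau$.

Some regular monomial of positive R-charge is nonzero on $O_\tau$. It vanishes on the critical locus, which is compact and R-invariant. So $O_\tau$ contains no critical point. Let $W^{(i)}$ be the sum of the terms of $W$ with $\langle a,b_j\rangle=\delta_{ij}$ for all $j$, and put $J=\{i:W^{(i)}\ne0\}$. Then the $W^{(i)}$, $i\in J$, have no common zero on $\mathbb T$.

Write $\lambda=k+\theta$ with $k\in\mathbb Z_{\ge0}$ and $0<\theta\le1$. If $\nu+\lambda\mathbf n=\sum\lambda_jb_j$, then $\lambda_i\in\theta+\mathbb Z_{\ge0}$ for $i\in J$. So $N_{\lambda,\tau}$ is a disjoint union of sets $\nu_0+\sum_J\mathbb Z_{\ge0}b_i$, where $\nu_0$ has $\lambda_i=\theta$ for all $i\in J$.

For $x\in\mathbb T_{\nu_0}$ we have $\operatorname{val}(\pi^kx^a)=\sum\lambda_j\langle a,b_j\rangle-\theta$. Consider $\pi^kW(x\prod_Jb_i(y_i))$ as a polynomial in $y$. Its nonconstant part has coefficients in $\mathcal O$ and reduces to the nonzero linear form $\sum W^{(i)}(\operatorname{ac}x)\,y_i$. This part therefore pushes Haar measure on $\mathcal O^J$ forward to Haar measure on $\mathcal O$, and the integral of $\psi(W)$ over $y\in\mathcal O^J$ vanishes. Integrating over $x$ finishes the proof. ∎

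The rest of the paper proves Theorem 1. "Bounded" always means bounded in terms of $d$.

## 4. Frames

A **frame** is a pair $(T,S)$ of disjoint subsets of $B$ such that $T\cup S$ is linearly independent and
$$2\sum_{t\in T}\langle a,t\rangle+\sum_{s\in S}\langle a,s\rangle\le2\qquad\text{for all }a\in A .$$
Its **defect** is $\delta=D-2|T|-|S|$.

For $t\in T$ let $A_t=\{a\in A:\langle a,t\rangle=1\}$. This set is nonempty, and its elements vanish on the rest of $T\cup S$. Choose $a_t\in A_t$, and put
$$A_0=A\setminus\bigcup A_t,\qquad M_Y=M\cap T^\perp,\qquad M_Z=M\cap(T\cup S)^\perp,\qquad \mathbf m_Y=\mathbf m-\sum a_t .$$
Let $N_Y,N_Z$ be the dual lattices and $\mathbb T_Y\to\mathbb T_Z$ the corresponding tori. Then
$$W=W_0+\sum_{t\in T}x^{a_t}f_t,\qquad W_0\in\mathbb C[M_Y],\quad f_t\in\mathbb C[M_Z].$$
We can write $\mathbf m=\sum p^\circ_aa$ with all $p^\circ_a>0$. Pairing with $T$, $\mathbf n$ and $S$ gives
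$$\sum_{A_t}p^\circ_a=1,\qquad\sum_{A_0}p^\circ_a=r-|T|,\qquad |S|\le2(r-|T|). \tag{2}$$

Let $Y\subset\mathbb T_Y$ and $Z\subset\mathbb T_Z$ be the common zero loci of the $f_t$. They are transversal intersections, so $Z$ is empty or smooth of dimension $\delta$. They carry the residue forms
$$\omega_Y=\frac{x^{\mathbf m_Y}\,d\log x}{\bigwedge df_t},\qquad\omega_Z=\frac{d\log x}{\bigwedge df_t}.$$

The integral of $\psi(yf)$ over $y\in\pi^{-k}\mathcal O$ is $q^k$ if $f\in\pi^{k+1}\mathcal O$, and $0$ otherwise. Apply this to the coordinates $x^{a_t}$ and let $k\to\infty$. For $\nu'\in N_Y$ we obtain
$$\sum_{\nu\mapsto\nu'}I_\nu=q^{-|T|}\int_{Y_{\nu'}}\psi(W_0)\,|\omega_Y| . \tag{3}$$
If some frame has $Z=\emptyset$, then $\mathcal E=0$ by (C). **From now on we assume that $Z\ne\emptyset$ for every frame.**

Let $U_t$ be the complex span of $A_t-a_t$. Let $\Xi$ be the span of generic vectors $\xi_t\in U_t$, $t\in T$. We identify the cotangent spaces of $\mathbb T_Z$ with $M_Z\otimes\mathbb C$.

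**Lemma 5.** *The components of $Z$ are conjugate under $\operatorname{Aut}(\mathbb C/\mathbb Q(c))$. At the generic point of each component, $(df_t)$ is a generic point of $\prod U_t$ over $\mathbb Q$. In particular the $\xi_t$ are linearly independent, and the generic cotangent space of $Z$ is $(M_Z\otimes\mathbb C)/\Xi$.*

*Proof.* Consider the variety over $\mathbb Q$ of pairs $(c,x)$ with all $f_t(x)=0$. In the coordinates $c'_a=c_ax^{a-a_t}$, it is the product of $\mathbb T_Z$ and the linear space given by $\sum_{A_t}c'_a=0$ for $t\in T$. So it is irreducible. The formulas $df_t=\sum c'_a(a-a_t)$ map it onto $\prod U_t$. Finally, $Z$ is its geometric generic fibre over the space of coefficients. ∎

Call $m\in M_Z$ **constant** if $m\in\Xi$. Equivalently, $x^m$ is constant on one component of $Z$, and hence on each. Constant vectors form a saturated sublattice. Call the frame **big** if
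$$\operatorname{span}(A_0)+\Xi=M_Y\otimes\mathbb C .$$

**Lemma 6.** *There is a frame of defect at most $3d$.*

*Proof.* By Carathéodory's theorem, $\mathbf n=\sum_{b\in B_0}\lambda_bb$ with $\lambda_b\ge0$, for some basis $B_0\subset B$ of $N_{\mathbb R}$. Then $\sum_b\lambda_b\langle a,b\rangle=1$ for all $a\in A$. Hence $\lambda_b\le1$, and
$$T=\{b:\lambda_b>\tfrac12\},\qquad S=\{b:\lambda_b=\tfrac12\}$$
is a frame.

Let $\varphi$ take the values $0,\frac13,\frac12,\frac23,1$ on the sets $\{0\},(0,\frac12),\{\frac12\},(\frac12,1),\{1\}$ respectively. Let $n_0,\dots,n_4$ count the $\lambda_b$ in these five sets. If positive numbers sum to $1$, then their $\varphi$-values sum to at least $1$: check the cases of one, two, and at least three summands. Thus $\sum_b\varphi(\lambda_b)\langle a,b\rangle\ge1$ for all $a$.

Multiplying by $p^\circ_a$ and summing gives $\sum_b\varphi(\lambda_b)\ge r$, that is,
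$$(n_0-n_4)+\tfrac13(n_1-n_3)\le d .$$
If $\lambda_t=1$, then $U_t$ is orthogonal to every $b$ with $\lambda_b>0$. So $n_4$ independent vectors $\xi_t$ lie in a space of dimension $n_0$, and $n_0\ge n_4$. Therefore $\delta=(n_0-n_4)+(n_1-n_3)\le3d$. ∎

**Lemma 7.** *For a frame $(T,S)$ of defect $\delta$, there is $J\subset T$ such that $(T\setminus J,S)$ is big and has defect at most $3\delta$. Constant vectors remain constant.*

*Proof.* Since $A$ spans, $M_Y\otimes\mathbb C=\operatorname{span}(A_0)+\sum U_t$. Choose $J$ minimal with
$$\operatorname{span}(A_0)+\Xi+\sum_{t\in J}U_t=M_Y\otimes\mathbb C .$$
All $U_t$ lie in $M_Z\otimes\mathbb C$, where $\Xi$ has codimension $\delta$. So $|J|\le\delta$. Removing $J$ from $T$ adds the sets $A_t$, $t\in J$, to $A_0$. The new frame is therefore big, of defect $\delta+2|J|$.

Let $m$ be constant, and write $m=\sum\lambda_t(\xi)\xi_t$ with rational functions $\lambda_t$. Differentiating with respect to $\xi_t$ gives $\lambda_tU_t\subset\Xi$. By minimality $U_t\not\subset\Xi$ for $t\in J$, so these $\lambda_t$ vanish. ∎

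## 5. A bounded model

Our graphs may have loops and multiple edges, and a loop counts twice at its vertex. A *matching* will mean a fractional perfect matching: nonnegative edge weights with total $1$ at each vertex. A set of vertices is *independent* if it contains no edge and no loop. We use two classical facts [LP]. Both follow by passing to the bipartite double cover.

* The polytope of nonnegative edge weights with prescribed integer totals at the vertices has half-integral vertices.
* (Tutte) A matching exists if and only if every independent set $J$ has at least $|J|$ neighbours.

Given a frame, form the graph $\mathcal G$ with vertex set $S\cup\{*\}$ and edge set $A_0\cup\{0\}$. The edge $a$ meets $s$ with multiplicity $\langle a,s\rangle$, and meets $*$ with multiplicity $2-\sum_s\langle a,s\rangle$. Put
$$\rho=r-|T|+1,\qquad\beta=2\rho-|S|=\delta-d+2,$$
$$\Pi=\Bigl\{w=\sum_{a\in A_0}p_aa:\ p_a\ge0,\ \sum p_a\le\rho,\ \langle w,s\rangle=1\text{ for all }s\in S\Bigr\}.$$
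This is the image of the polytope of weightings of $\mathcal G$ with total $1$ at each $s$ and $\beta$ at $*$. So **$2\Pi$ is a lattice polytope**.

Let $\Lambda=(2\Pi-2\mathbf m_Y)\cap M_Z$, and let $\mathbb C[\Lambda]$ be the span of the corresponding monomials. Define
$$h(\nu)=\langle\mathbf m,\nu\rangle-\min_\Pi\nu-\sum_{t\in T}\min_{A_t}\nu .$$
This depends only on the image of $\nu$ in $N_Z$.

Perturb the coefficients $p^\circ_a$ in (2). This shows that $\Pi+\sum\operatorname{conv}A_t$ contains a neighbourhood of $\mathbf m$ in $\mathbf m+M_Z\otimes\mathbb R$. It also shows that the vectors parallel to $\Pi$ form the space $\operatorname{span}(A_0)\cap S^\perp$. By the first statement and half-integrality,
$$h(\nu)\ge\tfrac12\qquad(0\ne\nu\in N_Z). \tag{4}$$
Directly from the definitions,
$$h(b)\le1\qquad(b\in B\cup\{-\mathbf n\}). \tag{5}$$

The set $B\cup\{-\mathbf n\}$ positively spans $N_{\mathbb R}$. Hence $\mathbb T_Z$ has a projective simplicial toric compactification $X$ whose rays are all spanned by images of elements of this set. Fix a component $Z_1$ of $Z$, and let $V$ be the normalization of its closure in $X$. For $g\in\mathbb C[\Lambda]$ not identically zero on $Z_1$, put
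$$\eta_g=\omega_Z^{\otimes2}/g .$$

**Proposition 8.**

1. *Each $\eta_g$ has no zeros on $V$. Thus $g\mapsto g\,\omega_Z^{-2}$ maps $\mathbb C[\Lambda]$ to $H^0(V,-2K_V)$.*
2. *For general $g$, all log discrepancies of $\eta_g$ are at least $\frac12$.*
3. *For big frames of bounded defect, $V$ lies in a bounded family.*

*Proof.* The form $\eta_g$ is the iterated residue of
$$\theta_g=\frac{(d\log x)^{\otimes2}}{g\prod f_t^2}.$$
Along the toric divisor of a primitive $\nu\in N_Z$, the log discrepancy of $\theta_g$ is at most $h(\nu)$, with equality for general $g$. By (5), $\theta_g$ has no zeros on $X$. Part 1 now follows from (B).

For part 2, take a smooth projective toric variety whose fan refines the normal fans of all the Newton polytopes. The closures of $\{f_t=0\}$ and $\{g=0\}$ are general members of base point free systems. So, together with the toric boundary, they have simple normal crossings. On the closure of $Z_1$, the divisor of $\eta_g$ therefore has simple normal crossings, with log discrepancies $h(\nu)$ and $\frac12$ along its components. By (4), all log discrepancies on all models are at least $\frac12$.

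Consequently $\Delta=-\frac12\operatorname{div}\eta_g$ is effective, $K_V+\Delta\sim_{\mathbb Q}0$, and $(V,\Delta)$ is $\frac12$-lc. If the frame is big, then
$$(\operatorname{span}(A_0)\cap S^\perp)+\Xi=M_Z\otimes\mathbb C .$$
By Lemma 5, the monomials in $\Lambda$ then define a generically finite map on $V$. So $\Delta$ is big, and (A) applies. ∎

## 6. Splitting off the quadratic variables

For $S_1\subset S$ let $\mathcal G(S_1)$ be the induced subgraph. Its edges are the $a\in A$ with $\sum_{s\in S_1}\langle a,s\rangle=2$, so it does not depend on $T$. Let $\Pi(S_1)$ be the set of sums $\sum p_aa$, where $p$ runs over the matchings of $\mathcal G(S_1)$. In particular $\Pi(\emptyset)=\{0\}$. When $\Pi(S_1)$ is nonempty, $2\Pi(S_1)$ is a lattice polytope.

Call a frame **split** if $\Pi(S)$ and all $\Pi(S\setminus s)$ are nonempty, and every lattice vector parallel to $\Pi(S)$ is constant.

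**Proposition 9.** *There is a big split frame of bounded defect.*

*Proof.* By Lemmas 6 and 7, there is a big frame $(T,S)$ of defect $\delta\le9d$. Let $V$ be its bounded model.

*Step 1: a degree function.* Suppose $\delta\ge1$. Let $C\subset V$ be a very general linear curve section in an embedding of bounded degree. It is smooth, lies in the smooth locus of $V$, and has bounded degree $-K_V\cdot C$. Each nonconstant monomial on $V$ is nonconstant on $C$.

For $p\in C$ define $\nu_p\in N_Z$ by $\langle m,\nu_p\rangle=\operatorname{ord}_px^m$. For a rational polytope $R$ parallel to $M_Z$, choose $m_0\in R$ and put
$$\deg R=-\sum_{p\in C}\ \min_{R-m_0}\nu_p .$$
Since $\sum\nu_p=0$, this does not depend on $m_0$. If $\delta=0$, put $\deg=0$.

The degree is nonnegative, translation invariant, monotone and Minkowski linear. It is an integer on lattice polytopes. If $\deg R=0$, then all lattice vectors parallel to $R$ are constant. By Proposition 8(1), $\deg2\Pi\le-2K_V\cdot C$, so $\deg2\Pi$ is bounded.

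*Step 2: an initial subset.* Take a half-integral weighting $p$ of $\mathcal G$ as in the definition of $\Pi$. The graph with $2p_a$ copies of each edge $a$ has degree $2$ at each $s$ and degree $2\beta$ at $*$. Removing $*$ leaves cycles and at most $\beta$ paths, whose ends are joined to $*$. Delete one end vertex from each path with an odd number of vertices. The remaining set $S_0$ has a matching, and $|S\setminus S_0|\le\beta$.

Every matching of $S_0$ extends to a weighting of $\mathcal G$ in the same way. Put weight $1$ on an edge from each deleted vertex to $*$, and put the remaining weight on the loop $0$. Thus a translate of $\Pi(S_0)$ lies in $\Pi$.

*Step 3: descent.* Consider the frames $(T_1,S_1)$ with $T\subset T_1$, $S_1\subset S$, $\Pi(S_1)\neq\emptyset$ and
$$\delta(T_1,S_1)+\deg2\Pi(S_1)\le\delta+\beta+\deg2\Pi .$$
The frame $(T,S_0)$ is one of them. Choose one with $|S_1|$ minimal.

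Suppose that a nonempty independent set $J\subset S_1$ has a set $J'$ of neighbours in $S_1$ with $|J'|=|J|$. Every matching then uses all its weight at $J'$ on edges to $J$. So $S_2=S_1\setminus(J\cup J')$ has a matching, and a translate of $\Pi(S_2)$ lies in $\Pi(S_1)$. Any $a\in A$ that is nonzero on some element of $J$ vanishes on $T_1\cup S_2$ and has total value $1$ on $J$. Hence $(T_1\cup J,S_2)$ is a frame with the same defect. This contradicts minimality.

So every nonempty independent set $J\subset S_1$ has more than $|J|$ neighbours. By Tutte's criterion, $\Pi(S_1\setminus s)\ne\emptyset$ for all $s\in S_1$. If $S_1\ne\emptyset$, adding matchings gives
$$\sum_{s\in S_1}\Pi(S_1\setminus s)\subset(|S_1|-1)\,\Pi(S_1).$$
If $\deg2\Pi(S_1)>0$, it follows that some $s$ has $\deg2\Pi(S_1\setminus s)\le\deg2\Pi(S_1)-1$. Removing $s$ raises the defect by only $1$, which again contradicts minimality.

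Thus $\deg\Pi(S_1)=0$. The lattice vectors parallel to $\Pi(S_1)$ are constant for $T$, and hence for $T_1\supset T$. So $(T_1,S_1)$ is split and has bounded defect. Lemma 7 makes it big and keeps it split. ∎

**Fix a big split frame $(T,S)$ of bounded defect.** From now on all the notation of §§4–5 refers to this frame.

Choose vertices $w$ of $\Pi(S)$ and $w_s$ of $\Pi(S\setminus s)$. Put
$$\mu_s=2w-2w_s\in M_Y,\qquad g_0=x^{2w-2\mathbf m_Y},\qquad\eta_0=\eta_{g_0}.$$
Here $g_0\in\mathbb C[\Lambda]$ because $\Pi(S)\subset\Pi$. Each $\mu_s$ is a linear combination of edges of $\mathcal G(S)$, and $\langle\mu_s,s'\rangle=2\delta_{ss'}$.

Let $a$ be an edge of $\mathcal G(S)$ with ends $s,s'$, possibly equal. Half the sum of $a$, a matching of $S\setminus s$ and a matching of $S\setminus s'$ is a matching of $S$. So there is a matching with all weights positive. Let $w_*\in\Pi(S)$ be its image.

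By perturbing this matching, we see that every lattice vector which lies in the span of the edges and is orthogonal to $S$ is parallel to $\Pi(S)$, hence constant. Writing $\equiv$ for congruence modulo constant vectors, we get
$$2a\equiv\mu_s+\mu_{s'},\qquad2w\equiv\sum_s\mu_s . \tag{6}$$

For $x\in Y$ write $x\cdot y=x\prod_{s\in S}s(y_s)$. Then $W_0(x\cdot y)$ is a polynomial of degree at most $2$ in $y$. Let $Q_x$ be its quadratic part.

**Lemma 10.** *For $x\in Y(\mathbb K)$ over $Z_1$, the form $Q_x$ is isometric to $\sum x^{\mu_s}y_s^2$, and $\det Q_x$ is a nonzero constant times $x^{2w}$. The critical value of $y\mapsto W_0(x\cdot y)$ is a function $\widehat W=g_1/g_0$ on $Z_1$, with $g_1\in\mathbb C[\Lambda]$.*

*Proof.* Fix a vertex $s_0$ in a connected component of $\mathcal G(S)$. By (6), on that component $\mu_s\equiv\mu_{s_0}+2\kappa_s$ for some $\kappa_s\in M_Y$. By saturation, each edge satisfies $a\equiv\mu_{s_0}+\kappa_s+\kappa_{s'}$. So this block of $Q_x$ is $x^{\mu_{s_0}}$ times a form with constant coefficients in the variables $x^{\kappa_s}y_s$.

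The nonzero coefficients of that form are algebraically independent, since $Z$ does not involve the $c_a$ with $a\in A_0$. The existence of a matching gives a permutation that sends each vertex to a neighbour. Its monomial in the determinant does not cancel, because permutations with the same monomial differ by reversing cycles. So the form is nondegenerate. It is a sum of squares over $\mathbb C$, and hence over $\mathcal A$. Together with (6), this proves the first statement.

The critical value is the determinant of the homogenized form divided by $\det Q_x$. Each exponent in the numerator is a sum of $|S|+1\le2\rho$ elements of $A_0$, and has value $2$ on every $s$. So it lies in $2\Pi$. ∎

The next lemma bounds the quadratic characters that will arise from Gaussian integration. Put
$$M_2=M_Z\cap\Bigl(2M_Y+\sum_s\mathbb Z\mu_s\Bigr).$$

**Lemma 11.** *Let $m\in M_2$, and let $P\subset V$ be a prime divisor that is not a pole of $\eta_0$. Then $\operatorname{ord}_Px^m$ is even.*

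*Proof.* Choose $k\ge1$ with $2kw_*\in M$, and consider on $X$ the form
$$\theta_*=\frac{(d\log x)^{\otimes2k}}{x^{2k(w_*-\mathbf m_Y)}\prod f_t^{2k}} .$$
Its residue on $V$ is a constant multiple of $\eta_0^k$, so the residue has order $0$ along $P$.

Consider a toric divisor of $X$ with primitive vector $\nu$, where $b\in B\cup\{-\mathbf n\}$ maps to $j\nu$, $j\ge1$. The log discrepancy of $\theta_*$ along it is
$$\frac1j\Bigl(\langle\mathbf m-w_*,b\rangle-\sum_t\min_{A_t}b\Bigr).$$
This is at most $1$ for $b\in B$, and at most $0$ for $b=-\mathbf n$ by (2). So $\theta_*$ has no zeros on $X$.

If the toric divisor is not a pole of $\theta_*$, then $j=1$, $b\in B$ and $\langle w_*,b\rangle=0$. In that case $b$ vanishes on every edge of $\mathcal G(S)$, hence on every $\mu_s$. So $x^m$ has even order along the divisor.

Let $p\in X$ be the image of the generic point of $P$. Suppose that a toric pole of $\theta_*$ passes through $p$. Since $X$ is simplicial, a multiple of this pole has a local equation $\phi$ at $p$. For large $l$, the form $\phi\,\theta_*^l$ has no zeros near $p$, but its residue vanishes along $P$. This contradicts (B).

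So the divisor of $x^m$ is even near $p$. The normalized cover obtained by adjoining $\sqrt{x^m}$ is étale in codimension one near $p$, and is étale over the torus. The pullback of $\theta_*$ therefore has no zeros over a neighbourhood of $p$. By (B), the pullback of $\eta_0^k$ to the induced cover of $V$ does not vanish over $P$. If $\operatorname{ord}_Px^m$ were odd, that cover would ramify over $P$ and the pullback would vanish there. ∎

## 7. Gaussian integration

Let $f$ be a quadratic polynomial on $\mathbb K^S$, with nondegenerate quadratic part $Q\cong\sum a_sy_s^2$ and critical value $f_0$. Its integral over any sufficiently large $\mathcal O$-lattice is
$$\int\psi(f)\,dy=q^{-|S|/2}\,|\det Q|^{-1/2}\,\psi(f_0)\prod_s\gamma(a_s), \tag{7}$$
where $\gamma(a)=\chi(\operatorname{ac}a)$ if $\operatorname{val}a$ is even, and $\gamma(a)=1$ otherwise. The required size of the lattice is locally uniform in $f$. This is Weil's formula [We]. The constants are found by integrating $\psi(ay^2)$ over $\mathcal O$ for $\operatorname{val}a\in\{0,1\}$.

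Let $z\in Z_1(\mathbb K)$. The fibre of $Y(\mathbb K)$ over $z$ is a torsor under $N_S\otimes\mathbb K^\times$, where $N_S=\operatorname{Hom}(M_Y/M_Z,\mathbb Z)$. The map
$$N_S\to\mathbb F_2^S,\qquad\nu\mapsto(\langle\mu_s,\nu\rangle)_s$$
has kernel $\mathbb ZS$. Let $\Gamma$ be its image. The homomorphism $(\mathbb K^\times)^S\to N_S\otimes\mathbb K^\times$ then has kernel of order $|\Gamma|$ and cokernel $\Gamma\otimes\mathbb K^\times$. It preserves Haar measure locally, since $q$ is odd.

Identify $\mathbb K^\times/\mathbb K^{\times2}$ with $\mathbb F_2^2$ using $\operatorname{val}$ and $\chi\circ\operatorname{ac}$. For $x$ over $z$, the square classes of the $x^{\mu_s}$ give a pair $(\alpha,\alpha')\in\mathbb F_2^S\times\mathbb F_2^S$. This identifies the set of $(\mathbb K^\times)^S$-orbits in the fibre with a coset of $\Gamma\times\Gamma$.

For $(e_s)\in\Gamma^\perp$, the vector $\sum e_s\mu_s$ is congruent modulo $2M_Y$ to an element of $M_2$. Hence the coset is determined by the square classes of the $x^m(z)$, $m\in M_2$, by a rule that does not depend on $q$.

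By Lemma 10, the product of the $\gamma$'s in (7) is $(-1)^{(\mathbf 1+\alpha)\cdot\alpha'}$, where $\mathbf 1=(1,\dots,1)$. Put $k_0=|\Gamma\cap\Gamma^\perp|$. Summing over the coset gives
$$\frac1{|\Gamma|}\sum_{(\alpha,\alpha')}(-1)^{(\mathbf 1+\alpha)\cdot\alpha'}=k_0\,\Theta(z),\qquad\Theta(z)\in\{0,\pm1\}.$$
Indeed, the sum over $\alpha'$ forces $\mathbf 1+\alpha\in\Gamma^\perp$. What remains is empty, or is the sum of a character over a coset of $\Gamma\cap\Gamma^\perp$.

On the orbit of $x$, the fibre measure $|\omega_Y/\omega_Z|$ is $|x^{\mathbf m_Y}|\,dy$. By Lemma 10,
$$|x^{\mathbf m_Y}|\,|\det Q_x|^{-1/2}\,|\omega_Z|=|\eta_0|^{1/2}.$$

Fix $\bar\nu\in N_Z$. Sum (3) over the $\nu'\mapsto\bar\nu$ that satisfy $\langle\mu_s,\nu'\rangle\ge-j$ for all $s$. The domain of integration has finite measure. In the coordinates $y$ on each orbit it is an $\mathcal O$-lattice, up to a null set. These lattices become large as $j\to\infty$, uniformly over the compact set $Z_{\bar\nu}$. Applying (7) over every component of $Z$ gives
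$$\sum_{\nu\mapsto\bar\nu}I_\nu=k_0\,q^{-|T|-|S|/2}\int_{Z_{\bar\nu}}\Theta\,\psi(\widehat W)\,|\eta_0|^{1/2}. \tag{8}$$

Now replace $W$ by $\lambda W$, with $\lambda\in\mathcal O^\times$. The left side of (8) is unchanged by Lemma 4. On the right, $\psi(\widehat W)$ becomes $\chi(\operatorname{ac}\lambda)^\epsilon\psi(\lambda\widehat W)$, where $\epsilon$ counts the $s$ with $\operatorname{val}x^{\mu_s}$ even. By (6),
$$\epsilon=|S|+\operatorname{val}g_0(z)\pmod2 .$$
Averaging over $\lambda$ replaces $\psi(\widehat W)$ by
$$\Psi(z)=\begin{cases}1&\epsilon\text{ even},\ \operatorname{val}\widehat W>0,\\-1/(q-1)&\epsilon\text{ even},\ \operatorname{val}\widehat W=0,\\\chi(\operatorname{ac}\widehat W)\sqrt q/(q-1)&\epsilon\text{ odd},\ \operatorname{val}\widehat W=0,\\0&\text{otherwise.}\end{cases}$$

The measure $|\eta_0|^{1/2}$ may have infinite total mass, so we introduce the height
$$\operatorname{ht}(z)=-\min_{m\in\Lambda}\operatorname{val}\,(x^m/g_0)(z).$$
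It depends only on $\bar\nu$, so we may also write $\operatorname{ht}(\nu)$. Fix a general $g\in\mathbb C[\Lambda]$. On $\{\operatorname{ht}\le R\}$ we have $|\eta_0|^{1/2}\le q^{R/2}|\eta_g|^{1/2}$. By Proposition 8(2), this set has finite measure.

We may therefore sum (8) over it. Since $D-r-|T|-|S|/2=(d+\delta)/2$, for each integer $R\ge0$ we get
$$q^{D-r}\sum_{\operatorname{ht}(\nu)\le R}I_\nu=k_0\,q^{(d+\delta)/2}\int_{\{z\in Z(\mathbb K):\ \operatorname{ht}(z)\le R\}}\Theta\,\Psi\,|\eta_0|^{1/2}. \tag{9}$$

## 8. Proof of Theorem 1

We show that the contribution of one component of $Z$ to (9), divided by $k_0$, is given by one of finitely many formulas.

**Bounded data.** Among the functions $x^m/g_0$, $m\in\Lambda$, choose a basis $\phi_1,\dots,\phi_l$ of their span on $V$. Then $\operatorname{ht}=-\min\operatorname{val}\phi_i$. By Proposition 8 and Lemma 10, $V$ is bounded, and
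$$\eta_0^{-1},\qquad\widehat W\eta_0^{-1},\qquad\phi_i\eta_0^{-1}$$
are sections of $-2K_V$. After stratifying the base of the bounded family, these spaces of sections form vector bundles. So $l$ is bounded, and $(V,\eta_0,\widehat W,\phi_1,\dots,\phi_l)$ belongs to a family of finite type that depends only on $d$.

We now use Noetherian induction, allowing finite base changes. First choose simultaneous log resolutions of these data. We may assume that the complements of the resulting normal crossing divisors, which include the exceptional divisors, form topological fibre bundles. By Lemma 11, each $x^m$ with $m\in M_2$ defines a class in $H^1(\,\cdot\,,\mathbb Z/2)$ of this complement.

That group is finite. Choose rational functions $\zeta_1,\dots,\zeta_j$ representing a basis of it on the geometric generic fibre, spread them out, and resolve again. We obtain a smooth projective model $V'$ of $V$ and a simple normal crossing divisor $\sum P_i$ with three properties:

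* The divisors of $\eta_0$, the $\phi$'s, the $\zeta$'s and $\widehat W$ (if it is nonzero) are supported on $\sum P_i$.
* Each $x^m$, $m\in M_2$, is a square times a product of $\zeta$'s.
* All these objects vary in finitely many algebraic families that depend only on $d$.

By the second property, $\Theta$ is a function of the square classes of $\zeta_1(z),\dots,\zeta_j(z)$. So it is a map $(\mathbb F_2^2)^j\to\{0,\pm1\}$, independent of $q$.

For a set $J$ of indices, let $\widetilde P_J$ be the product of the punctured normal bundles of the $P_i$, $i\in J$, over the open stratum $\bigcap_{i\in J}P_i\setminus\bigcup_{i\notin J}P_i$. Let $f$ run over the products of distinct nonzero functions among $\widehat W,\zeta_1,\dots,\zeta_j$, including the empty product. The leading coefficient of $f$ is a unit $\tilde f$ on $\widetilde P_J$.

Define the **type** to consist of:

* the dimension $\delta$ and the map $\Theta$;
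* whether $\widehat W=0$;
* the orders along the $P_i$ of $\eta_0$, $\widehat W$, the $\phi$'s and the $\zeta$'s;
* the Hodge–Deligne polynomials of the $\widetilde P_J$ and of their double covers $y^2=\tilde f$.

Hodge–Deligne polynomials are constructible in families, so only finitely many types occur for a given $d$.

**Evaluation.** We compute on $V'$ as for Igusa zeta functions [De]. A point $z\in V'(\mathbb K)$ outside $\bigcup P_i$ has positive contact orders $(n_i)_{i\in J}$, for some $J$, and a leading term $\tilde z\in\widetilde P_J(\mathbb F_q)$. In local coordinates, the set of points with given $(n_i)$ and $\tilde z$ has measure $q^{-\delta-\sum n_i}$.

On this set $\operatorname{ac}f(z)=\tilde f(\tilde z)$. The valuations of our functions are linear forms in $(n_i)$ determined by the type. So is the valuation $o(z)$ of the coefficient of $\eta_0$ in local coordinates. Since $\eta_0=\omega_Z^{\otimes2}/g_0$, and $d+\delta$ has the parity of $|S|$,
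$$\epsilon=d+\delta+o(z)\pmod2 .$$
Hence only integer powers of $q$ occur in $q^{(d+\delta-o(z))/2}\Psi(z)$.

Expand $\Theta\Psi$ as a linear combination of the signs $\chi(\tilde f(\tilde z))$. The contribution of $Z_1$ to the right side of (9) becomes
$$k_0\sum_{J,f}C_{J,f,R}(q)\sum_{\tilde z\in\widetilde P_J(\mathbb F_q)}\chi(\tilde f(\tilde z)). \tag{10}$$
Each $C_{J,f,R}$ is a finite combination of geometric series over sets defined by linear inequalities and parity conditions. For nonempty strata these series converge absolutely, because $\{\operatorname{ht}\le R\}$ has finite measure. So $C_{J,f,R}$ is a rational function of $q$ that depends only on $d$, the type and $R$. The inner sum in (10) is the number of points of the double cover $y^2=\tilde f$ minus the number of points of $\widetilde P_J$.

Let $k_1$ be the number of components of $Z$. By Lemma 5, we can transport all our choices from $Z_1$ to the other components by automorphisms of $\mathbb C$. These preserve Hodge–Deligne polynomials, so all components have the same type.

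By Lemma 4, the left side of (9) is also a finite combination of point counts with coefficients in $\mathbb Q(q)$. Applying (C) to (9) and (10) gives
$$L^{-r}\sum_{\nu\in\sigma^\vee\cap N,\ \operatorname{ht}(\nu)\le R}L^{-\langle\mathbf m,\nu\rangle}e(\nu)=k_0k_1\,\Phi_R(u,v),$$
where the sequence $(\Phi_R)_{R\ge0}$ depends only on $d$ and the type.

Let $R\to\infty$ in the region $|uv|>1$. The left side tends to $\mathcal E$. Hence
$$\frac{\mathcal E}{k_0k_1}=\lim_{R\to\infty}\Phi_R$$
depends only on $d$ and the type. Take $\mathcal F_d$ to consist of $0$ and these finitely many limits. ∎
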